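\documentclass[10pt,reqno]{amsart}
\usepackage[a4paper,margin=32mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}{Problem}
\newtheorem{hyp}{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Area}{\operatorname{Area}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\loc}{\mathrm{loc}}

\begin{document}

\title[Minimality of the Schoen--Wolfson cones]{The stable Schoen--Wolfson cones minimize area among Lagrangian disks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the cones $C_{p,q}$ that model the singularities of area-minimizing Lagrangian surfaces. Schoen and Wolfson proved that $C_{p,q}$ is unstable when $|p-q|>1$, and they conjectured that $C_{1,2}$ is the only one that minimizes area. We prove that, for every $p\geq 1$, the cone $C_{p,p+1}$ is the unique Lagrangian disk of least area spanning its boundary. Hence, for disks, the conjecture is right about $C_{1,2}$ and wrong about all the other stable cones. The result also holds among isotropic disks in $\Cc^N$. We read the Lagrangian constraint as a balance condition between the Jacobians of the complex coordinates, and we decouple the coordinates with a Lagrange multiplier. This multiplier is the logarithm of the modulus of a polynomial determined by the conformal structure of the competitor.
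\end{abstract}

\maketitle

\section{Introduction}

Lagrangian area minimization is a variational approach to the construction of minimal and special Lagrangian surfaces. One minimizes the area among the surfaces on which a symplectic form vanishes. The critical points are the Hamiltonian stationary surfaces of \cite{Oh}. Schoen and Wolfson \cite{SW} developed the existence and regularity theory for maps from a surface into a symplectic four-manifold. Their minimizers are smooth immersions away from finitely many points. Each of these is a branch point or has a non-flat tangent cone, which belongs to an explicit family $C_{p,q}\subset\Cc^2$ indexed by coprime positive integers. In this paper, we determine which of these cones minimize area among Lagrangian disks.

The question matters because the conical points are what can prevent a minimizer in a K\"ahler--Einstein surface from being a minimal surface. Singular minimizers do occur \cite{Wolfson}, \cite{MW}. Disks are the natural competitors in the mapping problem, since replacing a small piece of a surface by a disk does not change its topology.

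Two kinds of results bear on the question. The first concerns stability. In \cite{SW}, Section 7, the cones with $|p-q|>1$ and the multiple covers of the non-flat cones were shown to be unstable. The cones with $|p-q|=1$ were shown to be stable under Hamiltonian deformations supported away from the vertex. An indirect argument in the same work shows that at least one of them minimizes area among disks, but it does not identify that cone. Lee and Wang \cite{LW} resolved the cones with $p,q>1$ by Brakke flows. They offered this as evidence for a conjecture of Schoen and Wolfson, according to which $C_{1,2}$ is the only area-minimizing cone in the family.

The second kind concerns existence. The authors in \cite{GOR} constructed Hamiltonian stationary surfaces with isolated Schoen--Wolfson singularities, and they related these singularities to the optimal constant in Wente's inequality. Existence and partial regularity for area-minimizing Legendrian currents were obtained in \cite{Orriols}. To our knowledge, minimality had not been decided for any single one of the stable cones. One obstacle is that an ordinary calibration would also calibrate the multiple covers, which are unstable.

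Our method comes from the price formation model of Gomes, Gutierrez, and Ribeiro \cite{GGR}. There, $N$ agents are coupled by a balance condition on their trading rates. The price is the Lagrange multiplier of that condition: it cancels from the total cost, and it leaves each agent with an unconstrained convex problem. Here, the agents are the complex coordinates of a map, and their trading rates are their Jacobians.

Several other ingredients are borrowed. Multipliers for a Jacobian constraint are familiar as pressures in incompressible elasticity; see, for instance, \cite{Bevan}. The convexity of the individual problem is the sharp Wente inequality, which we prove by the level-set method of \cite{Topping}; its relevance to these cones was observed in \cite{GOR}. We also use a version of Morrey's almost conformal reparametrization and a duality argument in the manner of \cite{Hormander}. The new steps are the choice of the price, which depends on the competitor, and the sharp lower bounds for the individual costs at that price.

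We now state the problem. Let $p<q$ be coprime positive integers. Exchanging $p$ and $q$ gives a congruent cone, so this ordering loses nothing. Set
\[
\lambda=\sqrt{pq},\qquad a_1=\sqrt{\frac{q}{p+q}},\qquad a_2=\sqrt{\frac{p}{p+q}}.
\]
For $N\geq2$, define $u_0:\Cc\to\Cc^N$ by
\begin{equation}\label{eq:cone}
u_0(re^{i\theta})=r^{\lambda}\big(a_1e^{ip\theta},\,a_2e^{-iq\theta},\,0,\ldots,0\big).
\end{equation}
Away from the origin, $u_0$ is a conformal embedding, and its image is $C_{p,q}$. Let $D$ be the unit disk, and let $\Gamma$ be the restriction of $u_0$ to $\partial D$. We write $J\phi$ for the Jacobian determinant of a complex-valued function $\phi$ on the plane. The pull-back of the standard symplectic form by $u=(u^1,\ldots,u^N)$ is $\sum_jJu^j\,dx\wedge dy$.

\begin{problem}\label{prob:plateau}
Minimize
\[
\Area(u)=\int_D|u_x\wedge u_y|\,dx\,dy
\]
among the maps $u\in W^{1,2}(D;\Cc^N)$ whose trace is $\Gamma\circ\psi$, for some continuous $\psi:\partial D\to\partial D$ of degree one, and which satisfy the balance condition
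\begin{equation}\label{eq:balance}
\sum_{j=1}^NJu^j=0\quad\text{almost everywhere}.
\end{equation}
\end{problem}

We call these maps admissible. Condition \eqref{eq:balance} says that $u$ is Lagrangian if $N=2$, and isotropic in general. No symmetry, injectivity, or closeness to the cone is required. The map $u_0$ is admissible, and $\Area(u_0)=\pi\lambda$. The area measure of $u$ is the image of $|u_x\wedge u_y|\,dx\,dy$ under $u$. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $N\geq2$, $p\geq1$, and $q=p+1$. Then, every admissible map satisfies
\[
\Area(u)\geq\pi\sqrt{p(p+1)}.
\]
Equality holds if and only if $u$ covers the cone exactly once, in the sense that its area measure is the restriction of $\mathcal H^2$ to $u_0(D)$.
\end{theorem}

Together with the instability result of \cite{SW}, this completes the classification.

\begin{corollary}\label{cor:class}
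Let $p<q$ be coprime. The cone $C_{p,q}$ minimizes area among Lagrangian disks if and only if $q=p+1$.
\end{corollary}

Thus, for disks, $C_{1,2}$ is minimizing, but it is not the only minimizing cone. The conjecture can also be read with competitors of arbitrary genus. We do not decide that version.

The paper is arranged as follows. Section \ref{sec:notation} fixes the notation and states the classical results that we use. In Section \ref{sec:single}, we bound the cost of one coordinate at a given price. In Section \ref{sec:N}, we select the price, add the costs, and prove Theorem \ref{thm:main}. Section \ref{sec:radial} treats the radial price, for which the costs are explicit, and recovers the instability needed for Corollary \ref{cor:class}. Section \ref{sec:conclusion} discusses what remains open.

\section{Assumptions and notation}\label{sec:notation}

The following condition is in force in Sections \ref{sec:single} and \ref{sec:N}.

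\begin{hyp}\label{hyp:pq}
The integers $p\geq1$ and $q$ satisfy $q=p+1$.
\end{hyp}

Under Assumption \ref{hyp:pq}, we have
\begin{equation}\label{eq:arith}
p<\lambda<q,\qquad m^2+m=\lambda^2\ \text{ for }m\in\{p,-q\},\qquad k:=\frac{p+q}{\lambda}>2.
\end{equation}

We write $z=x+iy$, $D_R=\{|z|<R\}$, and $\partial,\bar\partial$ for the Wirtinger derivatives. For a complex-valued $\phi$,
\[
|\nabla\phi|^2=2\big(|\partial\phi|^2+|\bar\partial\phi|^2\big),\qquad
J\phi=\Im(\bar\phi_x\phi_y)=|\partial\phi|^2-|\bar\partial\phi|^2,
\]
and $d\Im(\bar\phi\,d\phi)=2J\phi\,dx\wedge dy$. Integrals with no measure indicated are taken with respect to $dx\,dy$. The norm and inner product of $L^2(\Cc)$ are $\|\cdot\|$ and $(\cdot,\cdot)$.

We use two classical results from function theory.

\begin{enumerate}
\item[(F1)] (Measurable Riemann mapping theorem; \cite{AIM}, Chapters 3 and 5.) Let $G$ be a measurable field of positive definite symmetric $2\times2$ matrices on $\Cc$. Suppose that the ratio of its eigenvalues is bounded and that $G=\mathrm{Id}$ outside $D$. Then, there is a quasiconformal homeomorphism $f$ of $\Cc$, holomorphic outside $\overline D$, such that $f(z)=z+O(1/z)$ at infinity and, almost everywhere,
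\[
Jf>0,\qquad \nabla f^{\top}\nabla f=Jf\,\frac{G}{\sqrt{\det G}}.
\]
Composition with $f^{-1}$ preserves $W^{1,2}_{\loc}$, and the chain rule and the change of variables formula hold.

\item[(F2)] (Area theorem; \cite{Pommerenke}, Chapter 1.) If $F(z)=z+O(1/z)$ is holomorphic and injective on $\{|z|>R\}$, its image contains $\{|z|>2R\}$. For $R'>R$, the function $F(z)-z$ is bounded on $\{|z|\geq R'\}$ by a constant depending only on $R$ and $R'$.
\end{enumerate}

We also use that points of the plane have zero $W^{1,2}$-capacity, and that Jacobians converge as distributions along weakly convergent sequences in $W^{1,2}$.

\section{The optimization problem for a single coordinate}\label{sec:single}

In this section, the price is given. We first show that the cost of one coordinate is convex. Then, we bound it from below for each of the two asymptotic behaviors in \eqref{eq:cone}.

Fix a monic polynomial $P$ of degree $p$, with zero set $Z$. On $\Cc\setminus Z$, let
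\[
t=\frac1p\log|P|,\qquad\theta=\frac1p\arg P,\qquad\rho=\frac{P'}{pP}.
\]
The function $\theta$ is defined only locally, but $dt+i\,d\theta=\rho\,dz$ is a smooth form on $\Cc\setminus Z$. Away from the zeros of $PP'$, the pair $(t,\theta)$ gives local conformal coordinates. The derivatives $\phi_t$ and $\phi_\theta$ do not depend on the branch of $\theta$. We write $dt\,d\theta=|\rho|^2dx\,dy$, so that
\[
\big(|\phi_t|^2+|\phi_\theta|^2\big)\,dt\,d\theta=|\nabla\phi|^2\,dx\,dy.
\]
Near infinity, we fix $\theta$ modulo $2\pi$ by requiring that $\xi=e^{t+i\theta}$ be the branch of $P^{1/p}$ with $\xi/z\to1$. Let $\Omega_\tau=\{|P|<e^{p\tau}\}$. We always take $T$ so large that $\Omega_T$ is a smooth Jordan domain and $\xi$ maps its exterior conformally onto $\{|\xi|>e^T\}$.

The price on $\Omega_T$ is
\[
\varpi=T-t=\int_{-\infty}^T\mathbf 1_{\Omega_\tau}\,d\tau,
\]
and the cost of $\phi\in W^{1,2}(\Omega_T;\Cc)$ is
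\begin{equation}\label{eq:cost}
I_T[\phi]=\int_{\Omega_T}|\nabla\phi|^2+2\int_{-\infty}^T\Big(\int_{\Omega_\tau}J\phi\Big)\,d\tau.
\end{equation}
The last term equals $2\int_{\Omega_T}\varpi J\phi$ whenever $\varpi J\phi$ is integrable. The next lemma shows that \eqref{eq:cost} is always meaningful.

\begin{lemma}\label{lem:wente}
The integral in $\tau$ in \eqref{eq:cost} converges absolutely, $I_T$ is a continuous quadratic form on $W^{1,2}(\Omega_T;\Cc)$, and
\begin{equation}\label{eq:positive}
I_T[\phi]\geq\int_{\Omega_T}|\phi_t|^2\,dt\,d\theta\geq0.
\end{equation}
\end{lemma}

\begin{proof}
Let $\phi$ be smooth on $\overline{\Omega_T}$. For all but finitely many $\tau$, the boundary of $\Omega_\tau$ is a finite union of smooth closed curves along which $\theta$ increases. By the argument principle, the total increase is $2\pi$. Hence, each curve is parametrized by $\theta$ with some period $L\leq2\pi$.

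On such a curve, expand $\phi$ in the functions $e^{i\nu\theta}$, with $\nu\in\frac{2\pi}{L}\mathbb Z$. All these frequencies satisfy $|\nu|\leq\nu^2$. Therefore, Stokes' theorem and Parseval's identity give
\[
\Big|2\int_{\Omega_\tau}J\phi\Big|=\Big|\int_{\partial\Omega_\tau}\Im(\bar\phi\phi_\theta)\,d\theta\Big|\leq\int_{\partial\Omega_\tau}|\phi_\theta|^2\,d\theta.
\]
Integrating in $\tau$, we get
\[
\int_{-\infty}^T\Big|2\int_{\Omega_\tau}J\phi\Big|\,d\tau\leq\int_{\Omega_T}|\phi_\theta|^2\,dt\,d\theta.
\]
By density and Fatou's lemma, this holds for all $\phi\in W^{1,2}(\Omega_T;\Cc)$. It gives the absolute convergence, \eqref{eq:positive}, and $I_T[\phi]\leq2\int_{\Omega_T}|\nabla\phi|^2$. A bounded quadratic form is continuous.
\end{proof}

Next, we rewrite the cost relative to the local functions $e^{\alpha t+im\theta}$. We call $\phi$ \emph{regular} if it is $C^1$ on $\Cc$, smooth on $\Cc\setminus Z$, and zero on $Z$. For $\alpha=\pm\lambda$ and $m\in\{p,-q\}$, define
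\[
A_{\alpha,m}=\partial-\frac{\alpha+m}{2}\,\rho,\qquad B_{\alpha,m}=\bar\partial-\frac{\alpha-m}{2}\,\bar\rho.
\]
These operators are single-valued on $\Cc\setminus Z$, and
\begin{equation}\label{eq:form}
A_{\alpha,m}\phi\,dz+B_{\alpha,m}\phi\,d\bar z=d\phi-\phi\,(\alpha\,dt+im\,d\theta).
\end{equation}

\begin{lemma}\label{lem:identity}
Let $\phi$ be regular, $\alpha=\pm\lambda$, $m\in\{p,-q\}$, and $\kappa=(2m+1)/\alpha$. Then,
\begin{align}\label{eq:identity}
I_T[\phi]={}&\int_{\Omega_T}\Big((2-\kappa)|A_{\alpha,m}\phi|^2+(2+\kappa)|B_{\alpha,m}\phi|^2\Big)\\
&+\int_{\partial\Omega_T}\Big(\alpha|\phi|^2+\frac\kappa2\Im\big(\bar\phi(\phi_\theta-im\phi)\big)\Big)\,d\theta.\nonumber
\end{align}
\end{lemma}

\begin{proof}
Write $n=|\phi|^2$, $\sigma=\Im(\bar\phi\phi_\theta)$, and $\delta=\Im(\bar\phi_t\phi_\theta)$. Applying Stokes' theorem on each $\Omega_\tau$, we have
\[
I_T[\phi]=\int_{\Omega_T}\big(|\phi_t|^2+|\phi_\theta|^2+\sigma\big)\,dt\,d\theta.
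\]
Let $a=\phi_t-\alpha\phi$ and $b=\phi_\theta-im\phi$. Then,
\begin{gather*}
|a|^2=|\phi_t|^2-\alpha n_t+\alpha^2n,\qquad |b|^2=|\phi_\theta|^2-2m\sigma+m^2n,\\
\Im(\bar ab)=\delta-\frac m2n_t-\alpha\sigma+\alpha mn.
\end{gather*}
We have $\kappa\alpha-2m=1$ and, by \eqref{eq:arith}, $\alpha^2+m^2-\kappa\alpha m=0$. Hence,
\begin{equation}\label{eq:pointwise}
|\phi_t|^2+|\phi_\theta|^2+\sigma=\Big[|a|^2+|b|^2-\kappa\Im(\bar ab)\Big]+\Big[\Big(\alpha-\frac{\kappa m}2\Big)n_t+\kappa\delta\Big].
\end{equation}
The form in \eqref{eq:form} equals $a\,dt+b\,d\theta$. Consequently,
\begin{align*}
\big(|a|^2+|b|^2\big)\,dt\,d\theta&=2\big(|A_{\alpha,m}\phi|^2+|B_{\alpha,m}\phi|^2\big)\,dx\,dy,\\
\Im(\bar ab)\,dt\,d\theta&=\big(|A_{\alpha,m}\phi|^2-|B_{\alpha,m}\phi|^2\big)\,dx\,dy.
\end{align*}
Thus, the first bracket in \eqref{eq:pointwise} gives the first integral in \eqref{eq:identity}. The second bracket, multiplied by $dt\wedge d\theta$, is the differential of
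\[
\Big(\alpha-\frac{\kappa m}2\Big)|\phi|^2\,d\theta+\frac\kappa2\Im(\bar\phi\,d\phi).
\]
This form is smooth on $\Cc\setminus Z$, including at the critical points of $P$. It is bounded near $Z$ because $\phi$ is $C^1$ and vanishes there. Stokes' theorem, with small disks about $Z$ removed and then shrunk, gives the boundary integral.
\end{proof}

We now prescribe the behavior at infinity. For $m\in\{p,-q\}$, we say that $\phi\in W^{1,2}_{\loc}(\Cc;\Cc)$ has \emph{type $m$} if, near infinity, $\phi=e^{\lambda t+im\theta}(1+g)$, where $g$ is smooth and
\begin{equation}\label{eq:type}
|g|+|g_t|+|g_\theta|=O(e^{-qt}),\qquad\int_0^{2\pi}g(t,\theta)\,d\theta=O(e^{-2qt}).
\end{equation}
The renormalized cost of such a function is
\[
R[\phi]=\lim_{T\to\infty}\big(I_T[\phi]-2\pi\lambda e^{2\lambda T}\big).
\]

\begin{lemma}\label{lem:renorm}
Let $\phi$ have type $m$. Then, $R[\phi]$ exists. There are regular functions $\phi_n$, equal to $\phi$ outside a fixed disk, such that $\phi_n\to\phi$ in $W^{1,2}_{\loc}$ and $R[\phi_n]\to R[\phi]$. If $\phi$ is regular, then $A_{\lambda,m}\phi$ and $B_{\lambda,m}\phi$ belong to $L^2(\Cc)$, and
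\begin{equation}\label{eq:R}
R[\phi]=(2-\kappa)\|A_{\lambda,m}\phi\|^2+(2+\kappa)\|B_{\lambda,m}\phi\|^2,\qquad\kappa=\frac{2m+1}{\lambda}.
\end{equation}
\end{lemma}

\begin{proof}
Suppose first that $\phi$ is regular. Then, $A_{\lambda,m}\phi$ and $B_{\lambda,m}\phi$ are locally bounded. By \eqref{eq:form} and \eqref{eq:type}, they are $O(|\rho|e^{(\lambda-q)t})$ at infinity. Because $\lambda<q$, they are square integrable. By \eqref{eq:type}, the boundary integral in \eqref{eq:identity}, with $\alpha=\lambda$, is
\[
e^{2\lambda T}\int_0^{2\pi}\Big(\lambda|1+g|^2+\frac\kappa2\Im\big((1+\bar g)g_\theta\big)\Big)\,d\theta=2\pi\lambda e^{2\lambda T}+O\big(e^{2(\lambda-q)T}\big).
\]
This proves \eqref{eq:R}.

For a general $\phi$, we obtain $\phi_n$ by mollifying in a large disk and cutting off near $Z$, which has zero capacity. Since $\phi_n=\phi$ outside a fixed disk, $\int_{\Omega_\tau}(J\phi_n-J\phi)=0$ for all $\tau\geq T_0$, with $T_0$ independent of $n$. Therefore, $I_T[\phi_n]-I_T[\phi]$ does not depend on $T\geq T_0$. It tends to zero as $n\to\infty$ by Lemma \ref{lem:wente}. The remaining claims follow.
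\end{proof}

For type $p$, the optimal function is explicit. It is
\[
\phi_0=e^{\lambda t+ip\theta}=|P|^{\lambda/p-1}P.
\]
This function is single-valued, and it is regular because $\lambda>p$.

\begin{proposition}\label{prop:first}
If $\phi$ has type $p$, then
\[
R[\phi]\geq\int_{\Cc}|(\phi-\phi_0)_t|^2\,dt\,d\theta\geq0.
\]
\end{proposition}

\begin{proof}
By Lemma \ref{lem:renorm}, we may assume that $\phi$ is regular. Let $\chi=\phi-\phi_0$. By \eqref{eq:form}, the operators $A_{\lambda,p}$ and $B_{\lambda,p}$ annihilate $\phi_0$. Hence, for $(\alpha,m)=(\lambda,p)$, the first integral in \eqref{eq:identity} is the same for $\chi$ and for $\phi$. The boundary integral for $\chi$ is $O(e^{2(\lambda-q)T})$. Thus, \eqref{eq:R} gives $R[\phi]=\lim_{T\to\infty}I_T[\chi]$, and we apply \eqref{eq:positive}.
\end{proof}

This argument is not available for type $-q$, because $e^{\lambda t-iq\theta}$ is multivalued unless $P$ has only one distinct root. Instead, we use the convexity of the cost through the adjoint operators.

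\begin{proposition}\label{prop:second}
If $\phi$ has type $-q$, then $R[\phi]\geq0$. Furthermore, suppose that $R[\phi]=0$ and that $\phi=e^{\lambda t-iq\theta}$ near infinity. Then, $P$ has only one distinct root, and $\phi=e^{\lambda t-iq\theta}$ on $\Cc\setminus Z$.
\end{proposition}

\begin{proof}
To prove the inequality, we may assume that $\phi$ is regular. Write
\[
A=A_{\lambda,-q}=\partial+\frac{q-\lambda}2\,\rho,\qquad B=B_{\lambda,-q}=\bar\partial-\frac{q+\lambda}2\,\bar\rho.
\]
Here, $\kappa=-k$, so \eqref{eq:R} reads
\begin{equation}\label{eq:R2}
R[\phi]=(k+2)\|A\phi\|^2-(k-2)\|B\phi\|^2.
\end{equation}

\emph{Step 1. An estimate for the adjoints.} The formal adjoints in $L^2(\Cc)$ are
\[
A^*=-\bar\partial+\frac{q-\lambda}2\,\bar\rho=-B_{-\lambda,-q},\qquad B^*=-\partial-\frac{q+\lambda}2\,\rho=-A_{-\lambda,-q}.
\]
Let $\chi\in C_c^\infty(\Cc\setminus Z)$, and take $T$ such that $\Omega_T$ contains its support. We apply \eqref{eq:identity} with $(\alpha,m)=(-\lambda,-q)$, for which $\kappa=k$. By \eqref{eq:positive},
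\begin{equation}\label{eq:adjoint}
(k+2)\|A^*\chi\|^2-(k-2)\|B^*\chi\|^2=I_T[\chi]\geq0.
\end{equation}

\emph{Step 2. The functions $A^*\chi$ are dense in $L^2(\Cc)$.} Let $F\in L^2(\Cc)$ be orthogonal to all of them. Then, $AF=0$ in the sense of distributions on $\Cc\setminus Z$. Put $\gamma=q-\lambda$, so that $0<\gamma<1$. Because $\partial t=\rho/2$, we have $\partial(e^{\gamma t}F)=0$. Thus, $H=e^{\gamma t}\bar F$ is holomorphic on $\Cc\setminus Z$.

The factor $e^{\gamma t}=|P|^{\gamma/p}$ is locally bounded. Hence, $H$ is square integrable near $Z$ and extends to an entire function. Since $e^t/|z|\to1$ at infinity,
\[
\int_{|z|>1}|H|^2|z|^{-2\gamma}<\infty.
\]
The mean of $|H|^2$ over $\{|z|=r\}$ is non-decreasing in $r$, and $\int_1^\infty r^{1-2\gamma}\,dr=\infty$. Therefore, $H=0$, and so $F=0$.

\emph{Step 3. Duality.} Because $\rho$ is holomorphic on $\Cc\setminus Z$, the operators $A$ and $B$ commute there. Hence, for $\chi\in C_c^\infty(\Cc\setminus Z)$,
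\[
(B\phi,A^*\chi)=(AB\phi,\chi)=(BA\phi,\chi)=(A\phi,B^*\chi).
\]
Using \eqref{eq:adjoint}, we obtain
\[
|(B\phi,A^*\chi)|\leq\sqrt{\frac{k+2}{k-2}}\,\|A\phi\|\,\|A^*\chi\|.
\]
Since $B\phi\in L^2(\Cc)$, Step 2 gives $(k-2)\|B\phi\|^2\leq(k+2)\|A\phi\|^2$. By \eqref{eq:R2}, $R[\phi]\geq0$.

\emph{Step 4. Equality.} Let $\phi$ be as in the second claim, not necessarily regular. For $\chi\in C_c^\infty(\Cc\setminus Z)$ and real $s$, we have $R[\phi+s\chi]\geq0=R[\phi]$. Differentiating at $s=0$, we find that $\phi$ is a weak solution of
\[
\Delta\phi+i\,\nabla\theta\cdot\nabla\phi=0\quad\text{in }\Cc\setminus Z.
\]
This equation is elliptic with real-analytic coefficients, so $\phi$ is real-analytic on $\Cc\setminus Z$. The functions $A\phi$ and $B\phi$ vanish near infinity, and hence on the connected set $\Cc\setminus Z$. By \eqref{eq:form}, $\phi$ is a single-valued continuation of $e^{\lambda t-iq\theta}$ to this set.

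Around a root of multiplicity $\ell$, the function $\theta$ increases by $2\pi\ell/p$. Thus, $p$ divides $q\ell$. As $p$ and $q$ are coprime, $\ell=p$.
\end{proof}

\section{The problem for $N$ coordinates}\label{sec:N}

Here, we replace Problem \ref{prob:plateau} by a problem for the Dirichlet energy on the whole plane, in which no price appears. We solve it by adding the bounds of Section \ref{sec:single}, and then we return to the area.

We call $(w,\zeta)$ an \emph{admissible pair} if
\begin{enumerate}
\item[(i)] $\zeta$ is holomorphic and has no zeros on $\{|z|>2\}$, and $\zeta(z)=z+O(1/z)$ at infinity;
\item[(ii)] $w\in W^{1,2}_{\loc}(\Cc;\Cc^N)$ satisfies \eqref{eq:balance}, and $w=u_0\circ\zeta$ on $\{|z|>2\}$.
\end{enumerate}
For a smooth Jordan domain $\Omega\supset\overline{D_2}$, define the excess
\begin{equation}\label{eq:excess}
\mathcal E[w,\zeta]=\frac12\int_\Omega|\nabla w|^2-\frac\lambda2\int_{\partial\Omega}|\zeta|^{2\lambda}\,d\arg\zeta.
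\end{equation}
In polar coordinates,
\begin{equation}\label{eq:coneenergy}
\frac12|\nabla u_0|^2\,dx\wedge dy=\lambda^2r^{2\lambda-1}\,dr\wedge d\theta=d\Big(\frac\lambda2r^{2\lambda}\,d\theta\Big).
\end{equation}
Pulling this identity back by $\zeta$ and using Stokes' theorem, we see that \eqref{eq:excess} does not depend on $\Omega$.

\begin{problem}\label{prob:plane}
Minimize $\mathcal E[w,\zeta]$ among all admissible pairs.
\end{problem}

The function $\zeta$ will record the conformal structure of a competitor. The next proof uses it to choose the price.

\begin{proposition}\label{prop:excess}
Suppose that Assumption \ref{hyp:pq} holds. Then, every admissible pair satisfies $\mathcal E[w,\zeta]\geq0$. Equality holds if and only if $\zeta(z)=z$ and $w=u_0$.
\end{proposition}

\begin{proof}
Let $P$ be the polynomial part of the Laurent series of $\zeta^p$ at infinity; that is, the $p$th Faber polynomial. It is monic of degree $p$ and has no term in $z^{p-1}$. We use the notation of Section \ref{sec:single} for this $P$. Because $\zeta^p=P+O(1/z)$, we have $(\zeta/\xi)^p=1+O(z^{-p-1})$. Hence, near infinity,
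\[
\zeta=\xi e^{\eta},\qquad\eta=O(\xi^{-q}),
\]
where $\eta$ is holomorphic in $\xi$. In particular, $\eta$ has mean zero in $\theta$, and $\eta$, $\eta_t$, and $\eta_\theta$ are $O(e^{-qt})$.

Write $w^1=a_1\phi^1$ and $w^2=a_2\phi^2$, and let $m_1=p$ and $m_2=-q$. Near infinity,
\begin{equation}\label{eq:asymptotic}
\phi^j=e^{\lambda t+im_j\theta}\exp\big(\lambda\Re\eta+im_j\Im\eta\big),\qquad j=1,2.
\end{equation}
Expanding the last exponential, we obtain \eqref{eq:type}. Thus, $\phi^1$ has type $p$, and $\phi^2$ has type $-q$. In the same way,
\begin{align}\label{eq:boundary}
\lambda\int_{\partial\Omega_T}|\zeta|^{2\lambda}\,d\arg\zeta&=\lambda e^{2\lambda T}\int_0^{2\pi}e^{2\lambda\Re\eta}\big(1+\Im\eta_\theta\big)\,d\theta\\
&=2\pi\lambda e^{2\lambda T}+O\big(e^{2(\lambda-q)T}\big).\nonumber
\end{align}
For $j\geq3$, the function $w^j$ has compact support, so $I_T[w^j]$ does not depend on large $T$. We denote it by $I[w^j]$.

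By the balance condition, the price cancels from the total cost:
\[
\sum_{j=1}^NI_T[w^j]=\int_{\Omega_T}|\nabla w|^2.
\]
We subtract \eqref{eq:boundary}, use $a_1^2+a_2^2=1$, and let $T\to\infty$. This gives
\begin{equation}\label{eq:decomposition}
2\,\mathcal E[w,\zeta]=a_1^2R[\phi^1]+a_2^2R[\phi^2]+\sum_{j=3}^NI[w^j].
\end{equation}
Every term on the right is non-negative, by Propositions \ref{prop:first} and \ref{prop:second} and Lemma \ref{lem:wente}.

Suppose now that $\mathcal E[w,\zeta]=0$, so that every term vanishes. Proposition \ref{prop:first} gives $(\phi^1-\phi_0)_t=0$. Since $\phi^1-\phi_0=O(e^{(\lambda-q)t})$ tends to zero, $\phi^1=\phi_0$ near infinity. By \eqref{eq:asymptotic}, $\eta=0$. Hence, $\phi^2=e^{\lambda t-iq\theta}$ near infinity, and Proposition \ref{prop:second} shows that $P$ has only one distinct root. As the coefficient of $z^{p-1}$ vanishes, $P=z^p$.

Therefore, $\zeta=\xi=z$, $t=\log|z|$, and $w^2=u_0^2$. The functions $w^1-u_0^1$ and $w^j$, for $j\geq3$, vanish near infinity. Their radial derivatives vanish by Proposition \ref{prop:first} and \eqref{eq:positive}. Thus, $w=u_0$. Conversely, this pair has zero excess by \eqref{eq:coneenergy}.
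\end{proof}

It remains to turn an admissible map into an admissible pair whose excess is almost the difference of the areas.

\begin{proof}[\bf Proof of Theorem \ref{thm:main}]
Let $u$ be admissible.

\emph{Step 1. The boundary parametrization.} Because $\psi$ has degree one, we can write $\psi(e^{i\theta})=e^{i(\theta+\sigma(\theta))}$, with $\sigma$ continuous and periodic. Since $\Gamma$ is a smooth embedding, $\theta+\sigma$ is locally a smooth function of the trace of $u$. Hence, $\sigma\in H^{1/2}$. Extend $\sigma$ to a real function in $W^{1,2}(D_2\setminus\overline D)$ with zero trace on $\partial D_2$, and extend $u$ to this annulus by $\Gamma(e^{i(\theta+\sigma)})$.

On the annulus, the differential of $u$ has rank at most one. Thus, \eqref{eq:balance} still holds, and the area measure is unchanged. After rescaling the domain, we may assume that $u=u_0$ on $\partial D$. We extend $u$ by $u_0$ to the rest of $\Cc$.

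\emph{Step 2. The inequality.} For $0<\epsilon<1$, let
\[
G_\epsilon=\nabla u^\top\nabla u+\epsilon\big(1+|\nabla u|^2\big)\,\mathrm{Id}\quad\text{in }D,
\]
and $G_\epsilon=\mathrm{Id}$ elsewhere. The ratio of its eigenvalues is at most $1+1/\epsilon$. Let $f_\epsilon$ be given by (F1), set $w_\epsilon=u\circ f_\epsilon^{-1}$, and let $\zeta_\epsilon$ be the restriction of $f_\epsilon^{-1}$ to $\{|z|>2\}$. By (F2), $f_\epsilon(\overline D)\subset\overline{D_2}$. The chain rule multiplies all the Jacobians $Ju^j$ by the same factor. Hence, $(w_\epsilon,\zeta_\epsilon)$ is an admissible pair.

By \eqref{eq:coneenergy}, the boundary term subtracted in \eqref{eq:excess} equals $\frac12\int_{f_\epsilon^{-1}(\Omega)}|\nabla u_0|^2$. Outside $\overline D$, the map $f_\epsilon$ is conformal and $u=u_0$, so the contributions of that region cancel. Changing variables in $D$, we get
\[
\mathcal E[w_\epsilon,\zeta_\epsilon]=\frac12\int_D\operatorname{tr}\big(G_\epsilon^{-1}\nabla u^\top\nabla u\big)\sqrt{\det G_\epsilon}-\pi\lambda.
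\]
Because $\nabla u^\top\nabla u\leq G_\epsilon$, the trace is at most $2$. Proposition \ref{prop:excess} gives
\begin{equation}\label{eq:sandwich}
0\leq\mathcal E[w_\epsilon,\zeta_\epsilon]\leq\int_D\sqrt{\det G_\epsilon}-\pi\lambda.
\end{equation}
By dominated convergence, the right-hand side tends to $\Area(u)-\pi\lambda$ as $\epsilon\to0$. This proves the inequality.

\emph{Step 3. Equality.} Suppose that $\Area(u)=\pi\lambda$. By \eqref{eq:sandwich}, $\mathcal E[w_\epsilon,\zeta_\epsilon]\to0$. By (F2), along a sequence $\epsilon\to0$, the functions $\zeta_\epsilon$ converge locally uniformly on $\{|z|>2\}$ to a function $\zeta=z+O(1/z)$. It has no zeros because $|\zeta_\epsilon|>1$. Hence, $w_\epsilon\to u_0\circ\zeta$ smoothly on compact subsets of $\{|z|>2\}$.

Taking $\Omega=D_3$ in \eqref{eq:excess}, we see that $w_\epsilon$ is bounded in $W^{1,2}(D_3)$. Along a subsequence, it converges weakly in $W^{1,2}_{\loc}(\Cc)$ to a map $w$. The Jacobians converge as distributions, so $(w,\zeta)$ is admissible. By lower semicontinuity, $\mathcal E[w,\zeta]\leq0$. Proposition \ref{prop:excess} then gives $w=u_0$ and $\mathcal E[w,\zeta]=0$. In particular, the Dirichlet energies on $D_3$ converge, and so $w_\epsilon\to u_0$ strongly in $W^{1,2}_{\loc}(\Cc)$.

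Let $\varphi\in C_c(\Cc^N)$. By (F2), the functions $\varphi(w_\epsilon)$ vanish outside a fixed disk. Changing variables and passing to the limit, we obtain
\[
\int_\Cc\varphi(u)\,|u_x\wedge u_y|=\int_\Cc\varphi(w_\epsilon)\,|(w_\epsilon)_x\wedge(w_\epsilon)_y|\longrightarrow\int_\Cc\varphi(u_0)\,|(u_0)_x\wedge(u_0)_y|.
\]
The maps $u$ and $u_0$ agree outside $D$. Therefore, their restrictions to $D$ have the same area measure. Since $u_0$ is injective, this measure is $\mathcal H^2$ restricted to $u_0(D)$. Conversely, a map with this area measure has area $\pi\lambda$.
\end{proof}

\section{The radial price}\label{sec:radial}

In this section, $p<q$ are arbitrary coprime integers and $z=e^{t+i\theta}$. We compute the costs at the price that supports the cone itself. This explains the role of Assumption \ref{hyp:pq}.

On $D$, take $\varpi=-(q-p)\log|z|$. For $\phi\in C^1(\overline D)$ with Fourier series $\sum_m\phi_m(t)e^{im\theta}$, the cost is
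\begin{equation}\label{eq:radial}
I[\phi]=\int_D\big(|\nabla\phi|^2+2\varpi J\phi\big)=2\pi\sum_{m\in\mathbb Z}\int_{-\infty}^0\Big(|\phi_m'|^2+m(m+q-p)|\phi_m|^2\Big)\,dt.
\end{equation}
For $m=p$ and $m=-q$, we have $m(m+q-p)=\lambda^2$. Hence, both non-zero coordinates of $u_0$ are critical points of $I$. Consequently, if $u$ satisfies \eqref{eq:balance} and $u-u_0\in C_c^\infty(D\setminus\{0\})$, then
\begin{equation}\label{eq:exact}
\int_D|\nabla u|^2-\int_D|\nabla u_0|^2=\sum_{j=1}^NI[u^j-u_0^j].
\end{equation}

If $q-p=1$, all the coefficients in \eqref{eq:radial} are non-negative. Each coordinate of the cone then minimizes its own cost, and the Jacobians balance. This is the analogue of the equilibrium in \cite{GGR}. If $q-p\geq2$, some coefficients are negative. We use them to give a short proof of the instability found in \cite{SW}.

\begin{proposition}[Schoen and Wolfson]\label{prop:unstable}
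If $q-p\geq2$, then $u_0$ does not solve Problem \ref{prob:plateau}.
\end{proposition}

\begin{proof}
It is enough to consider $N=2$. Fix an integer $\ell$ with $p<\ell<q$. Given a real function $b\in C_c^\infty((-\infty,0))$, define $c=(c_1,c_2)$ by
\[
\lambda(a_1c_1-a_2c_2)=\lambda b+b',\qquad pa_1c_1-qa_2c_2=\ell b.
\]
This system is solvable because $p\neq q$. Let
\[
v=\big(c_1(t)e^{i(p-\ell)\theta},\ c_2(t)e^{i(\ell-q)\theta}\big).
\]
By \eqref{eq:radial},
\[
I[v^1]+I[v^2]=2\pi\int_{-\infty}^0\Big(|c'|^2-(\ell-p)(q-\ell)|c|^2\Big)\,dt.
\]
Take $b(t)=b_0(t/L)$ with $b_0\neq0$. As $L\to\infty$, we have $\int|c'|^2\,dt\to0$ and $\int|c|^2\,dt\to\infty$. Fix $L$ such that $I[v^1]+I[v^2]<0$.

Let $\omega(V,W)=\Im\sum_j\overline{V^j}W^j$ be the symplectic form. The definition of $c$ gives
\begin{align*}
\omega(v,du_0)&=e^{\lambda t}\Big(\lambda(a_1c_1-a_2c_2)\sin(\ell\theta)\,dt+(pa_1c_1-qa_2c_2)\cos(\ell\theta)\,d\theta\Big)\\
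&=d\big(e^{\lambda t}b\sin(\ell\theta)\big).
\end{align*}
Since $u_0$ is an embedding away from the origin, there is a smooth function $h$, compactly supported in the punctured open unit ball, with $h\circ u_0=e^{\lambda t}b\sin(\ell\theta)$. Define $X$ by $\omega(X,\cdot)=dh$. The field $v-X\circ u_0$ is $\omega$-orthogonal to the cone, which is Lagrangian. Hence, it equals $du_0(Y)$ for a vector field $Y$ compactly supported in $D\setminus\{0\}$.

Let $\Phi^X_s$ and $\Phi^Y_s$ be the flows of $X$ and $Y$. The maps $u_s=\Phi_s^X\circ u_0\circ\Phi^Y_s$ are admissible, and $u_s=u_0+sv+O(s^2)$ in $C^1$. By \eqref{eq:exact}, for small $s\neq0$,
\[
\Area(u_s)\leq\frac12\int_D|\nabla u_s|^2=\pi\lambda+\frac{s^2}2\big(I[v^1]+I[v^2]\big)+O(s^3)<\pi\lambda.\qedhere
\]
\end{proof}

Corollary \ref{cor:class} follows from Theorem \ref{thm:main} and Proposition \ref{prop:unstable}.

\begin{remark}
For $p=1$, the polynomial in the proof of Proposition \ref{prop:excess} is always $P=z$, so the radial price is enough. For $p\geq2$, keeping the radial price would leave a term of order $z^{-2}$ in $\eta$. Its contribution to the costs is of order $e^{(2\lambda-4)T}$, which is unbounded. The Faber polynomial removes exactly the terms $z^{-\ell}$ with $\ell<\lambda$. In doing so, it splits the pole of the price into $p$ poles of weight $1/p$, and Lemma \ref{lem:wente} shows that convexity survives.
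\end{remark}

\section{Conclusions and further directions}\label{sec:conclusion}

For the Schoen--Wolfson cones, stability is equivalent to minimality among Lagrangian disks. Each $C_{p,p+1}$ is the unique least-area Lagrangian disk bounded by a real-analytic embedded curve. Hence, the list of singularities in the local regularity theory of \cite{SW} cannot be shortened, and every density $\sqrt{p(p+1)}$ occurs. Because half the Dirichlet integral dominates the area, with equality for $u_0$, these maps also minimize the Dirichlet energy among Lagrangian maps with the same boundary values. The case $p=1$ shows that such minimizers need not be better than $C^{1,\sqrt2-1}$.

We have not proved minimality among oriented surfaces of higher genus, or among Legendrian currents. Genus zero enters the proof in two essential places. It provides the polynomial $P$, and it gives the vanishing in Step 2 of Proposition \ref{prop:second}, which the holomorphic differentials of a surface of positive genus would obstruct. It remains to be seen whether another price handles that case, or whether handles lower the area of some of the cones.

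\end{document}
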